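\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,fullpage,mathpazo}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\sgn}{\operatorname{sgn}}

\title{On Split Cuts and Split Branching:\\ Cutting Planes Does Not Polynomially Simulate Stabbing Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A split disjunction can be used to generate a cut or to branch. Branching leads to the Stabbing Planes proof system, which polynomially simulates Cutting Planes. Beame et al.\ conjectured that the converse fails, and we prove that it does. We construct explicit CNF formulas of size $n^{O(1)}$ that have Stabbing Planes refutations of size $n^{O(1)}$, while every Cutting Planes refutation has length $n^{\Omega(\log n/\log\log n)}$. The lower bound allows arbitrary coefficients, and it extends to split cuts and to semantic Cutting Planes. It also holds for monotone real interpolants, so that the quasi-polynomial interpolation theorem of Gläser and Pfetsch cannot be made polynomial. Finally, we show that no single polynomial bounds the cost of the simulation even when the branching coefficients have quasi-polynomial magnitude.
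\end{abstract}

\paragraph{Mathematics Subject Classification (MSC2020):} 90C10, 90C57, 03F20, 68Q17

\section{Introduction}

Cutting and branching are the two basic ways in which an integer programming solver proves infeasibility or optimality. Both can be based on the \emph{split disjunctions} of \citet{CKS}. The standard model for cutting is the \emph{Cutting Planes} proof system \citep{CCT}, whose Chvátal--Gomory cuts come from splits with one empty side. The model for branching on arbitrary splits is \emph{Stabbing Planes} \citep{Beame}. Every proof by Chvátal--Gomory or split cuts translates into a branching tree of comparable size \citep{Beame,Basu}.

The opposite direction is less clear. For $0/1$ problems and disjunctions on single variables, cuts are at least as efficient as branching \citep{Dash05,Basu}. In fixed dimension, pure integer programs have split cut proofs of polynomial size \citep{BN}. In general, \citet{Beame} conjectured that Cutting Planes cannot simulate Stabbing Planes efficiently, and they proposed the Tseitin formulas as a witness. However, \citet{DT} translated the known quasi-polynomial branching proofs of these formulas into Cutting Planes. \citet{Fleming21} then obtained a quasi-polynomial simulation of all Stabbing Planes proofs with coefficients of quasi-polynomial magnitude. Moreover, the main tool for Cutting Planes lower bounds, interpolation by monotone real circuits \citep{Pudlak}, applies to branching as well, with a quasi-polynomial loss \citep{GP}. To our knowledge, no superpolynomial separation has been known for CNF formulas, or for any polytopes in the $0/1$ cube.

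In this paper, we give such a separation. We define \emph{routing formulas}, which have branching trees of polynomial size (Theorem~\ref{thm:upper}). We then prove a lower bound in a model that contains Cutting Planes, split cuts and monotone real interpolants (Theorem~\ref{thm:lower}). Together, these results separate size $n^{O(1)}$ from size $n^{\Omega(\log n/\log\log n)}$ (Theorem~\ref{thm:main}). In particular, the loss in the theorem of \citet{GP} is necessarily superpolynomial. The simulation of \citet{Fleming21} cannot be replaced by a polynomial one either (Corollary~\ref{cor:small}).

Our argument loosely resembles the way in which \citet{LM} compare formulations of periodic timetabling. They show that a binarization does not strengthen the split closure by carrying each surviving point into the larger formulation along a \emph{mixed-integer-compatible map}. The same maps let them treat the factors of a Cartesian product separately. We need a statement of the same kind: our formulas describe independent blocks of integer variables with a wide range, and we must show that binary digits and auxiliary variables are of little use to a cutting plane proof. Affine maps that preserve whole closures cannot achieve this, because the split rank in the cube is at most the dimension \citep{BCC}. We therefore transport points by non-affine maps that only have to respect the lines of one given short proof. The product structure then allows us to leave a part of the formula on which the proof has made progress, and to start afresh in another part (Lemma~\ref{lem:flip}).

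Other ingredients have precedents, too. Hiding variables behind pointers is due to \citet{RM}. Discarding a few exceptional assignments for each line goes back to \citet{HC} and is central to dag-like lifting \citep{GGKS,Lovett}. Protecting a point by two opposite neighbors is the classical method for rank bounds \citep{CCH}. Our argument forces short proofs to be deeper than the number of variables, in the spirit of the supercritical trade-offs of \citet{Razborov}.

Section~\ref{sec:systems} recalls the proof systems. Section~\ref{sec:formulas} introduces the formulas and their branching trees. We develop the tools for moving points in Section~\ref{sec:moving}, and combine them to obtain the separation in Section~\ref{sec:comparing}. Section~\ref{sec:conclusion} contains closing remarks.

\section{Branching and Cutting}
\label{sec:systems}

We first fix the proof systems, and then reduce all lower bounds to a single model. We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm.

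\subsection{Proof Systems}

Let $F$ be a CNF formula in $\nu$ variables. Its polytope $P(F)\subseteq[0,1]^\nu$ is obtained by requiring that the literals of each clause sum to at least $1$. A \emph{split disjunction} has the form $\beta^\top z\le\beta_0\ \vee\ \beta^\top z\ge\beta_0+1$ with $(\beta,\beta_0)\in\mathbb Z^\nu\times\mathbb Z$.

\begin{definition}[\citealp{Beame}]
A \emph{Stabbing Planes refutation} of $F$ is a binary tree in which the two edges leaving an inner node carry the two sides of a split disjunction. For each leaf, no point of $P(F)$ may satisfy all inequalities on the path to that leaf. This is certified by Farkas multipliers.
\end{definition}

Throughout the paper, $\varphi\ge2$ is a fixed integer.

\begin{definition}
An inequality is a \emph{$\varphi$-term cut} for a polyhedron $P\subseteq\mathbb R^\nu$ if there are polyhedra $D_1,\dots,D_\varphi$ covering $\mathbb Z^\nu$ such that the inequality is valid for each $P\cap D_j$. A \emph{refutation by $\varphi$-term cuts} starts from $P(F)$ and adds such cuts one at a time until the polytope is empty.
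\end{definition}

Split cuts are $2$-term cuts. This includes Chvátal--Gomory, mixed-integer rounding and lift-and-project cuts. In particular, Cutting Planes refutations are refutations by $2$-term cuts. In \emph{semantic Cutting Planes} \citep{FHL}, one may infer from two linear inequalities any linear inequality that they imply on $\{0,1\}^\nu$.

\subsection{Real Refutations}

Divide the variables of $F$ into two groups, and let $\mathcal A$ and $\Omega$ be the sets of $0/1$ assignments to these groups. The following model is also known as a dag-like real protocol or a triangle-dag \citep{Sokolov,HP18,GGKS}.

\begin{definition}
A \emph{real refutation} of length $L$ consists of \emph{lines} $v\in[L]$, each given by two arbitrary functions $f_v\colon\mathcal A\to\mathbb R$ and $g_v\colon\Omega\to\mathbb R$. A pair $(a,\omega)$ \emph{violates} $v$ if $g_v(\omega)>f_v(a)$. Every pair must violate the line $L$, and each line $v$ must be of one of two kinds:
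\begin{enumerate}[(1)]
\item an \emph{axiom}: there is a clause of $F$ that is falsified by all pairs violating $v$;
\item a \emph{derived line}: there are at most $\varphi$ earlier lines, its \emph{premises}, such that every pair violating $v$ violates a premise.
\end{enumerate}
\end{definition}

Let $\chi(\omega)$ be the incidence vector of the clauses that are not satisfied by $\omega\in\Omega$, and let $\chi'(a)$ be that of the clauses that are satisfied by $a\in\mathcal A$. A \emph{monotone real interpolant} is a circuit that outputs $1$ on every $\chi(\omega)$ and $0$ on every $\chi'(a)$, and whose gates are non-decreasing real functions of at most $\varphi$ arguments \citep{HP17,Fleming17}. Its size is the number of gates, including the inputs.

\begin{lemma}
\label{lem:models}
\begin{enumerate}[\normalfont(1)]
\item A semantic Cutting Planes refutation is a real refutation.
\item If $P(F)$ is given by $m_0$ inequalities and is refuted by $m_1$ cuts with $\varphi$ terms, then $F$ has a real refutation of length at most $\varphi(m_0+m_1+1)^2$.
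\item A monotone real interpolant of size $L$ yields a real refutation of length at most $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every linear inequality can be written as $g(\omega)\le f(a)$. The variable bounds are never violated, so they are derived lines without premises.

(2) We argue as \citet{Dash10} does for split cuts. Consider a cut with terms $D_1,\dots,D_\varphi$. By Farkas' lemma, there is for each $j$ a non-negative combination $E_j$ of the current inequalities such that every point of $D_j$ satisfying $E_j$ satisfies the cut. The cut is hence a derived line with premises $E_1,\dots,E_\varphi$. Each $E_j$, and also the final contradiction, is obtained through at most $m_0+m_1$ partial sums. This gives at most $(\varphi m_1+2)(m_0+m_1)$ lines.

(3) For a gate $v$, let $g_v(\omega)$ and $f_v(a)$ be its values on $\chi(\omega)$ and $\chi'(a)$. An input is violated exactly when its clause is falsified. All other gates are derived lines by monotonicity, and the output is always violated.
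\end{proof}

\section{Routing Formulas}
\label{sec:formulas}

Our formulas describe a sequence of comparisons between large numbers, in which earlier outcomes determine the numbers to be compared next. They assert that none of the possible sequences of outcomes occurs.

\subsection{Blocks and Routes}

Let $w$ be a power of two, and set
\[
d\coloneqq1+3\log w,\qquad q\coloneqq2^{d-1}=w^3,\qquad k\coloneqq2w,\qquad n\coloneqq2^{dk},\qquad M\coloneqq n^4 .
\]
The second parameter is an integer $\mu$ with $2\le\mu\le\sqrt n$. It determines
\[
m\coloneqq\mu w^3,\qquad B\coloneqq mw^3,\qquad N\coloneqq2^B,\qquad T\coloneqq\mu^{w/2}.
\]
We always assume that $w$ is sufficiently large in terms of $\varphi$. All asymptotic statements refer to $w\to\infty$ and are uniform in $\mu$. Note that
\begin{equation}
\label{eq:params}
\log n=(6+o(1))\,w\log w,\qquad w\log n=o(q),\qquad m<B\le n,\qquad T\le n^{w/4}.
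\end{equation}

We identify each sign vector $\sigma\in\{\pm1\}^d$ with its flipped version $-\sigma$, and write $\langle\sigma\rangle\coloneqq\{\sigma,-\sigma\}$. Let $Q$ be the set of these $q$ classes. For $i\in[k]$, a \emph{block of level $i$} is a word $b\in Q^{i-1}$. There are at most $q^k\le n$ blocks. Each block $b$ carries two vectors $y_b,\tau_b\in\{0,\dots,N-1\}^d$, whose entries are encoded by $B$ binary variables each.

\begin{definition}
A \emph{route} is a sequence $\lambda=(\sigma_1,\dots,\sigma_k)$ of sign vectors. It \emph{visits} the blocks $b_i\coloneqq\langle\sigma_1\rangle\cdots\langle\sigma_{i-1}\rangle$ for $i\in[k]$, and its \emph{address} is the word $\langle\sigma_1\rangle\cdots\langle\sigma_k\rangle$. Its \emph{comparisons} are the $dk$ scalar conditions in
\[
\sgn(y_{b_i}-\tau_{b_i})=\sigma_i,\qquad i\in[k].
\]
Here, signs are taken entrywise, and $\sgn(0)\coloneqq+1$.
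\end{definition}

There are exactly $n$ routes. For given $(y,\tau)$, the comparisons determine $\sigma_1,\sigma_2,\dots$ one after another. Hence there is exactly one route all of whose comparisons hold. We call it \emph{the route of $(y,\tau)$}.

\begin{example}
\label{ex:default}
Let $\mathbf 1\coloneqq\langle(1,\dots,1)\rangle$. Suppose that the route of $(y,\tau)$ visits $b$, and that $y$ agrees with $\tau$ on the blocks $b,b\mathbf1,b\mathbf{11},\dots$ up to level $k$. Then the route visits all of these blocks.
\end{example}

\subsection{The Clauses}

Fix a route $\lambda$ and number its comparisons by $r\in[dk]$. Comparison $r$ can be written as $\kappa+\xi-\eta\ge1$. For the sign $+1$, we take $\kappa=1$, and $\xi$ and $\eta$ are the relevant entries of $y$ and $\tau$. For the sign $-1$, we take $\kappa=0$ and exchange the two entries. In terms of the binary digits $\xi_\ell,\eta_\ell$, define
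\[
\Delta_{r,0}\coloneqq\kappa,\qquad \Delta_{r,\ell+1}\coloneqq\Delta_{r,\ell}+2^\ell(\xi_\ell-\eta_\ell)\quad(0\le\ell<B).
\]
The comparison then reads $\Delta_{r,B}\ge1$. On the whole unit cube, we have $1-2^\ell\le\Delta_{r,\ell}\le2^\ell$. At a $0/1$ point, therefore, $\Delta_{r,\ell+1}\ge1$ holds if and only if at least two of the conditions $\Delta_{r,\ell}\ge1$, $\xi_\ell=1$ and $\eta_\ell=0$ hold.

The route $\lambda$ \emph{owns} private \emph{auxiliary variables} $c_{r,0},\dots,c_{r,B}$ for $r\in[dk]$, and $s_0,\dots,s_{dk}$. Let $F_\lambda$ consist of the following clauses, for all $r\in[dk]$ and $0\le\ell<B$:
\begin{gather}
c_{r,0}\quad\text{if comparison $r$ has }\kappa=1,\label{eq:start}\\
c_{r,\ell}\wedge\xi_\ell\to c_{r,\ell+1},\qquad
c_{r,\ell}\wedge\neg\eta_\ell\to c_{r,\ell+1},\qquad
\xi_\ell\wedge\neg\eta_\ell\to c_{r,\ell+1},\label{eq:carry}\\
s_0,\qquad s_{r-1}\wedge c_{r,B}\to s_r,\qquad\neg s_{dk}.\label{eq:chain}
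\end{gather}

\begin{lemma}
\label{lem:canonical}
Suppose that comparison $r$ of $\lambda$ belongs to the block $b$ and fails at $(y,\tau)$. Then $F_\lambda$ is satisfied by an assignment to its auxiliary variables that depends only on $r$, $y_b$ and $\tau_b$.
\end{lemma}
\begin{proof}
Set $c_{r,\ell}=1$ if and only if $\Delta_{r,\ell}\ge1$, and set $c_{r',\ell}=1$ for all $r'\ne r$. This satisfies \eqref{eq:start} and \eqref{eq:carry}. Set $s_{r'}=1$ if and only if $r'<r$. Since $c_{r,B}=0$, this satisfies \eqref{eq:chain}.
\end{proof}

We call these the \emph{canonical values} for the \emph{witness} $r$.

Let $U$ be the set of the auxiliary variables of all routes, so that $|U|=O(ndkB)\le n^3$. A \emph{cell} is a pair $(u,j)\in U\times[M]$, and its owner is the owner of $u$. For each cell, we introduce a \emph{pointer variable} $\pi_{u,j}$ and a \emph{table variable} $x_{u,j}$.

\begin{definition}
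The \emph{routing formula} $F(w,\mu)$ has the variables $\pi$ and $x$ and the binary digits of $y$ and $\tau$. It contains the \emph{pointer clause} $\pi_{u,1}\vee\dots\vee\pi_{u,M}$ for each $u\in U$. Moreover, for each clause $E$ of each $F_\lambda$, with auxiliary variables $u_1,\dots,u_h$, and for all $j_1,\dots,j_h\in[M]$, it contains the \emph{copy}
\[
\neg\pi_{u_1,j_1}\vee\dots\vee\neg\pi_{u_h,j_h}\vee E[u_1\coloneqq x_{u_1,j_1},\dots,u_h\coloneqq x_{u_h,j_h}].
\]
We divide the variables into the groups $a=(\tau,\pi)$ and $\omega=(y,x)$.
\end{definition}

Each clause in \eqref{eq:carry} has at most $M^2$ copies, and each clause in \eqref{eq:chain} has at most $M^3$. Thus $F(w,\mu)$ has $O(n^{13}\log n)$ clauses. Its number of variables lies between $n$ and $n^8$.

\subsection{A Small Branching Tree}

\begin{theorem}
\label{thm:upper}
The formula $F(w,\mu)$ has a Stabbing Planes refutation with $O(n^{13}\log n)$ nodes, in which all coefficients have $O(B)$ bits.
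\end{theorem}
\begin{proof}
We use two routines. To \emph{establish} an integral inequality, we branch on it and its integer negation, refute the negation, and continue on the other side. To \emph{look up} $u\in U$, we branch on $\pi_{u,1},\pi_{u,2},\dots$ until some $\pi_{u,j}$ equals $1$, and then branch on $x_{u,j}$. The branch on which all these pointer variables vanish contradicts the pointer clause. A look-up takes $O(M)$ nodes. We abbreviate $z(u,j)\coloneqq1-\pi_{u,j}+x_{u,j}$. On the cube, $z(u,j)\ge0$, with equality exactly if $\pi_{u,j}=1$ and $x_{u,j}=0$.

We first branch on the comparisons, level by level. This produces one node for each route $\lambda$, at which $\Delta_{r,B}\ge1$ holds for all $r$. Below this node, we establish
\begin{equation}
\label{eq:carry-ineq}
\Delta_{r,\ell}\le2^\ell z(c_{r,\ell},j)\qquad\text{for all }r\in[dk],\ j\in[M],
\end{equation}
for $\ell=0,\dots,B$ in turn. Assume the negation, and branch on $z(c_{r,\ell},j)\ge1$. That side is empty because $\Delta_{r,\ell}\le2^\ell$. On the other side, we have $z(c_{r,\ell},j)=0$ and $\Delta_{r,\ell}\ge1$. For $\ell=0$, this contradicts either $\kappa=0$ or a copy of \eqref{eq:start}. For $\ell\ge1$, we look up $c_{r,\ell-1}$, obtaining a value $c$, and branch on $\xi_{\ell-1}$ and $\eta_{\ell-1}$. Each outcome is contradictory:
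\begin{enumerate}[(a)]
\item If at least two of $c$, $\xi_{\ell-1}$ and $1-\eta_{\ell-1}$ equal $1$, then a copy of \eqref{eq:carry} is falsified.
\item If $\xi_{\ell-1}=0$ and $\eta_{\ell-1}=1$, then $\Delta_{r,\ell}=\Delta_{r,\ell-1}-2^{\ell-1}\le0$.
\item Otherwise, $\xi_{\ell-1}=\eta_{\ell-1}$ and $c=0$. Then $\Delta_{r,\ell}=\Delta_{r,\ell-1}\le0$ by \eqref{eq:carry-ineq} for $\ell-1$.
\end{enumerate}

Next, we establish $z(s_r,j)\ge1$ for all $j$, for $r=0,\dots,dk$ in turn. For $r=0$, these are clauses. For $r\ge1$, assume $z(s_r,j)\le0$, and look up $s_{r-1}$ and $c_{r,B}$. The first value cannot be $0$ by the previous step. The second cannot be $0$ by \eqref{eq:carry-ineq} and $\Delta_{r,B}\ge1$. If both are $1$, a copy of \eqref{eq:chain} is falsified. Finally, a look-up of $s_{dk}$ contradicts either an established inequality or a copy of $\neg s_{dk}$.

Each route requires $O(dkBM^2+dkM^3)=O(n^{12}\log n)$ nodes. All disjunctions have coefficients of $O(B)$ bits. The contradictions above only substitute fixed values and variable bounds into a constant number of inequalities, so multipliers of $O(B)$ bits suffice as well.
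\end{proof}

\section{Moving Points along a Refutation}
\label{sec:moving}

In this section, we suppose that $F(w,\mu)$ has a real refutation of length $L\le T$. Our plan is to fix $a=(\tau,\pi)$ and to walk from the last line to an axiom, always holding a point $\omega$ that violates the current line $v$. Before each step, we modify $\omega$ without decreasing $g_v(\omega)$. We first change its route, and then adjust a few table variables.

\subsection{A Filtration}

We begin by discarding points that leave too little room for modification. Consider the following partitions of $\Omega$:
\begin{enumerate}[(I)]
\item For a block $b$ and a set $P$ of at most $w$ blocks, let $E$ consist of $P$ and all prefixes of $b$, including $b$. Partition $\Omega$ according to the value of $(y_E,x)$.
\item For a set $C$ of at most $w$ cells, partition $\Omega$ according to the value of $(y,x_C)$.
\end{enumerate}
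These are at most $n(n+1)^w+(n^7+1)^w\le n^{8w}$ partitions. Set $\varepsilon\coloneqq n^{-9w}$.

\begin{lemma}
\label{lem:filtration}
There are sets $S_0\subseteq S_1\subseteq\dots\subseteq S_{2T}=\Omega$ with $|S_0|\ge(1-o(1))|\Omega|$ and the following property. If $t<2T$, $v\in[L]$, $Z$ is a class of one of the partitions, and $\omega\in S_t\cap Z$, then
\begin{equation}
\label{eq:dense}
|\{\omega'\in S_{t+1}\cap Z\mid g_v(\omega')\ge g_v(\omega)\}|>\varepsilon|Z|.
\end{equation}
\end{lemma}
\begin{proof}
Given $S_{t+1}$, let $S_t$ consist of those $\omega\in S_{t+1}$ that satisfy \eqref{eq:dense} for all $v$ and all classes $Z\ni\omega$. Fix $v$ and $Z$. Among the points of $S_{t+1}\cap Z$ that fail \eqref{eq:dense}, take one with the smallest value of $g_v$. Its set in \eqref{eq:dense} contains all failing points, so there are at most $\varepsilon|Z|$ of them. In total, we discard at most a fraction $2TLn^{8w}\varepsilon\le2n^{-w/2}$ of $\Omega$.
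\end{proof}

The filtration depends only on the functions $g_v$. It is fixed before $\tau$ and $\pi$ are chosen.

\subsection{Changing the Route}

During the walk, a few table variables must keep their canonical values.

\begin{definition}
A \emph{record} $R=(C,\rho,\alpha)$ consists of a set $C$ of at most $w$ cells with distinct auxiliary variables, a comparison $\rho(\lambda)$ of each route $\lambda$ that owns a cell of $C$, and a vector $\alpha\in\{0,1\}^C$. Given $\tau$, a point $(y,x)$ \emph{obeys} $R$ if $x_C=\alpha$ and, for each $(u,j)\in C$ with owner $\lambda$,
\begin{enumerate}[(1)]
\item the comparison $\rho(\lambda)$ fails at $(y,\tau)$, and
\item $\alpha_{u,j}$ is the canonical value of $u$ for the witness $\rho(\lambda)$.
\end{enumerate}
We denote by $P(R)$ the set of blocks to which the comparisons $\rho(\lambda)$ belong.
\end{definition}

We have $|P(R)|\le w$. By Lemma~\ref{lem:canonical}, obeying $R$ depends on $y$ and $\tau$ only through the blocks in $P(R)$. There are at most $(2dk)^w$ records with a given set $C$, and at most $n^{8w}$ records altogether.

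Set $K\coloneqq n^{12w}$. We identify $\{0,\dots,N-1\}$ with $\mathbb Z_N$. For $\zeta\in\mathbb Z_N^d$, let $\|\zeta\|$ be the largest cyclic distance of an entry from $0$. For a \emph{counter vector} $e\in\{0,\dots,m\}^k$, let $\Omega_\tau(e,R)$ be the set of points $(y,x)$ that obey $R$ and satisfy
\[
\|y_{b_i}-\tau_{b_i}\|<K^{e_i}\qquad\text{for all }i\in[k],
\]
where $b_1,\dots,b_k$ are the blocks visited by the route of $(y,\tau)$. The \emph{address of $(y,x)$} is the address of that route. Finally, put
\[
e^{+i}\coloneqq(e_1,\dots,e_{i-1},e_i+1,0,\dots,0).
\]

The next lemma is the main step. It changes the route at level $i$ at the cost of one unit of $e_i$, and it resets all later counters.

\begin{lemma}
\label{lem:flip}
There is a choice of $\tau$ with the following properties.
\begin{enumerate}[\normalfont(1)]
\item $S_0$ contains a point $(y,x)$ with $y=\tau$.
\item Let $0\le t<T$ and $v\in[L]$, let $e$ be a counter vector, and let $R$ be a record. Let $i$ be a level with $e_i<m$ that contains no block of $P(R)$. If $W\coloneqq S_{2t}\cap\Omega_\tau(e,R)$ is non-empty, then $S_{2t+1}\cap\Omega_\tau(e^{+i},R)$ contains $\varphi w+1$ points with distinct addresses at which $g_v$ is at least $\max_Wg_v$.
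\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\tau$ uniformly at random. By Lemma~\ref{lem:filtration}, (1) holds with probability $1-o(1)$. Call $\tau$ \emph{central} if all its entries lie in $[K^m,N-1-K^m]$. This fails with probability at most $2ndK^m/N$, which is $o(1)$ because $\log K=o(w^3)$ and $\log N=mw^3$.

Fix $t,v,e,R,i$ as in (2), and a block $b$ of level $i$. Let $E$ consist of $P(R)$ and all prefixes of $b$, including $b$. Consider the following conditions on a point $(y,x)$:
\begin{enumerate}[(a)]
\item It obeys $R$.
\item The route of $(y,\tau)$ visits $b$, and its blocks $b_{i'}$ with $i'<i$ satisfy $\|y_{b_{i'}}-\tau_{b_{i'}}\|<K^{e_{i'}}$.
\item $\|y_b-\tau_b\|<K^{e_i}$.
\end{enumerate}
Since $b\notin P(R)$, conditions (a) and (b) involve $y$ and $\tau$ only on $E\setminus\{b\}$. For $\gamma\in Q$, let $D_\gamma$ be the set of blocks $b\gamma,b\gamma\mathbf1,b\gamma\mathbf{11},\dots$ up to level $k$. It is empty if $i=k$. The sets $D_\gamma$ are pairwise disjoint. Call $\gamma$ \emph{free} if $D_\gamma\cap P(R)=\emptyset$, in which case also $D_\gamma\cap E=\emptyset$. At least $q-w$ classes are free. We now define two bad events.

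\emph{Too few fresh starts.} Condition on $\tau_E$. If no point of $S_{2t}$ satisfies (a)--(c), then the first bad event does not occur. Otherwise, let $\omega^*=(y^*,x^*)$ maximize $g_v$ among these points, with ties broken by a fixed order. The point $\omega^*$ and the set
\[
Y\coloneqq\{(y,x^*)\in S_{2t+1}\mid y_E=y_E^*,\ g_v(y,x^*)\ge g_v(\omega^*)\}
\]
are determined by $\tau_E$. All points of $Y$ satisfy (a)--(c). By \eqref{eq:dense}, $Y$ has density greater than $\varepsilon$ in its class of type (I).

Call a free class $\gamma$ \emph{hit} if some $(y,x^*)\in Y$ has $y=\tau$ on $D_\gamma$. These events are independent, as they concern disjoint parts of $\tau$ outside $E$. The probability $p_\gamma$ that $\gamma$ is hit is the density of the projection of $Y$ to the coordinates $y_{D_\gamma}$, where $p_\gamma=1$ if $D_\gamma=\emptyset$. A set is contained in the product of its projections, so
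\[
\prod_{\gamma\text{ free}}p_\gamma>\varepsilon .
\]
By \eqref{eq:params}, at least $q-w-\log(1/\varepsilon)\ge q/2$ free classes therefore have $p_\gamma\ge1/2$. The first bad event is that at most $\varphi w$ classes are hit. Since $\varphi w\le q/8$, Hoeffding's inequality bounds its probability by $\exp(-q/16)$.

\emph{A peak at $\tau_b$.} Now condition instead on all of $\tau$ except $\tau_b$. For $\gamma=\langle\sigma\rangle\in Q$ and $\zeta\in\mathbb Z_N^d$, define
\[
\Phi_\gamma(\zeta)\coloneqq\max\left\{g_v(y,x)\ \middle|\ 
\begin{array}{l}(y,x)\in S_{2t+1}\text{ satisfies (a) and (b)},\\
y=\tau\text{ on }D_\gamma,\quad\|y_b-\zeta\|<K^{e_i}\end{array}\right\},
\]
with $\max\emptyset=-\infty$. The function $\Phi_\gamma$ does not depend on $\tau_b$. Call $\zeta$ a \emph{peak} for $\gamma$ if
\[
\Phi_\gamma(\zeta)>\Phi_\gamma(\zeta+hK^{e_i}\sigma)\qquad\text{for all integers $h$ with }0<|h|<K.
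\]
For any $\zeta$, there is at most one $h\in\{0,\dots,K-1\}$ such that $\zeta+hK^{e_i}\sigma$ is a peak, since two such peaks would each have a larger value than the other. Averaging over $\zeta$ shows that peaks have density at most $1/K$. The second bad event is that $\tau_b$ is a peak for some $\gamma$. It has probability at most $q/K$.

There are at most $TL(m+1)^kn^{8w}n\le n^{11w}$ choices of $(t,v,e,R,b)$. By \eqref{eq:params},
\[
n^{11w}\bigl(\exp(-q/16)+q/K\bigr)=o(1).
\]
We can hence fix a central $\tau$ that satisfies (1) and avoids all bad events.

To verify (2), take a maximizer of $g_v$ over $W$, and let $b$ be the block of level $i$ on its route. This point satisfies (a)--(c), so $\omega^*$ exists and $g_v(\omega^*)\ge\max_Wg_v$. Let $\gamma=\langle\sigma\rangle$ be one of the at least $\varphi w+1$ classes that are hit. Then $\Phi_\gamma(\tau_b)\ge g_v(\omega^*)$. As $\tau_b$ is not a peak, there is an $h$ with $0<|h|<K$ and
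\[
\Phi_\gamma(\tau_b+hK^{e_i}\sigma)\ge g_v(\omega^*).
\]
Let $(y,x)\in S_{2t+1}$ attain the maximum on the left. Then
\[
y_b\equiv\tau_b+hK^{e_i}\sigma+\delta\pmod N
\]
for an integer vector $\delta$ whose entries have absolute value less than $K^{e_i}$. The entries of $hK^{e_i}\sigma+\delta$ are non-zero, have the same signs as those of $h\sigma$, and have absolute value less than $K^{e_i+1}\le K^m$. Since $\tau$ is central, the congruence is an equation over the integers. Thus $\sgn(y_b-\tau_b)=\pm\sigma$.

For either sign, the route of $(y,\tau)$ continues from $b$ with the letter $\gamma$. By Example~\ref{ex:default}, its remaining blocks are those of $D_\gamma$, on which $y=\tau$. Hence $(y,x)\in\Omega_\tau(e^{+i},R)$, and its address is $b\gamma\mathbf1\cdots\mathbf1$. Different classes $\gamma$ give different addresses.
\end{proof}

We fix this $\tau$ from now on. For each tuple $(t,v,e,R,i)$ to which Lemma~\ref{lem:flip}\,(2) applies, we also fix $\varphi w+1$ points as provided there, and call them its \emph{successors}.

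\subsection{Adjusting the Auxiliary Variables}

We turn to the pointer variables. For a map $p\colon U\to[M]$, let $\Gamma_p\coloneqq\{(u,p(u))\mid u\in U\}$ be the set of selected cells. We show that, for a suitable $p$, each line restricts only a few of them.

\begin{lemma}
\label{lem:table}
There are a map $p$ and sets $C(t,v,e)\subseteq\Gamma_p$ of fewer than $w$ cells, for all $0\le t<T$, $v\in[L]$ and counter vectors $e$, with the following properties.
\begin{enumerate}[\normalfont(1)]
\item $C(0,L,0)=\emptyset$.
\item Let $(y,x)$ be a successor of $(t,v,e,R,i)$, where $R$ has the cell set $C=C(t,v,e)$. Let $J\subseteq\Gamma_p\setminus C$ with $|J|\le\varphi w$, and let $\alpha'\in\{0,1\}^J$. Then there is $(y,x')\in S_{2t+2}$ with
\[
x'_C=x_C,\qquad x'_J=\alpha',\qquad g_v(y,x')\ge g_v(y,x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(t,v,e)$ and a set $C$ of at most $w$ cells. Consider a successor $(y,x)$ of a tuple $(t,v,e,R,i)$ in which $R$ has the cell set $C$. Since $(y,x)\in S_{2t+1}$, the set
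\[
Y\coloneqq\{(y,x')\in S_{2t+2}\mid x'_C=x_C,\ g_v(y,x')\ge g_v(y,x)\}
\]
has density greater than $\varepsilon$ in its class of type (II).

Call a set $J$ of at most $\varphi w$ cells outside $C$ \emph{deficient} if the projection of $Y$ to $x'_J$ is not all of $\{0,1\}^J$. If there are $h$ pairwise disjoint deficient sets, then $\varepsilon<(1-2^{-\varphi w})^h$, so that $h\le2^{\varphi w}\ln(1/\varepsilon)$. The union of a maximal family of disjoint deficient sets meets every deficient set. Let $H(C)$ be obtained by uniting these sets of cells over all records $R$ with cell set $C$, all levels $i$, and all successors. Then $H(C)\cap C=\emptyset$, and
\[
|H(C)|\le(2dk)^w\cdot k\cdot(\varphi w+1)\cdot\varphi w\,2^{\varphi w}\ln(1/\varepsilon)=2^{(1+o(1))w\log w}\le n .
\]
None of these sets depends on $p$.

Now choose $p$ uniformly at random. Start with $C=\emptyset$. While $|C|<w$ and $H(C)\cap\Gamma_p\ne\emptyset$, add a cell of this intersection to $C$. There are at most $n^w$ possible sequences of $w$ added cells. Each consists of distinct cells, and so it lies in $\Gamma_p$ with probability at most $M^{-w}$. The process thus reaches size $w$ with probability at most $n^{-3w}$.

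There are at most $TL(m+1)^k\le n^{5w/2}$ triples $(t,v,e)$. Moreover, the process for $(0,L,0)$ adds a cell with probability at most $n/M$. Hence there is a $p$ for which this process adds no cell and all processes stop before reaching size $w$. Let $C(t,v,e)$ be the final set $C$. Then $H(C)\cap\Gamma_p=\emptyset$, so no set $J$ as in (2) is deficient.
\end{proof}

\subsection{Scheduling the Moves}

Lemma~\ref{lem:flip} does not apply at levels that contain a block of the current record, and these levels can change in every step. We model this by a game that starts at $e=0$. In each round, an opponent forbids at most $w$ of the $k=2w$ levels. We then choose an allowed level $i$ and replace $e$ by $e^{+i}$.

\begin{lemma}
\label{lem:game}
There is a strategy that keeps all entries of $e$ at most $m$ for $T$ rounds.
\end{lemma}
\begin{proof}
The game is finite and has perfect information. It therefore suffices to beat each deterministic strategy of the opponent with positive probability.

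In each round, draw an independent positive integer $X$ with $\Pr[X>j]=\mu^{-j}$ for $j\ge0$. If $X\le w$, choose the $X$-th largest allowed level. Otherwise give up, which we count as choosing level $0$. The probability of ever giving up is at most $T\mu^{-w}=\mu^{-w/2}$.

Fix $i\in[k]$, and call a round \emph{relevant} if the chosen level is at most $i$. Conditional on the past and on being relevant, a round chooses $i$ with probability at most $1-1/\mu$. Indeed, if $i$ is the $j$-th largest allowed level with $j\le w$, then this probability is $\Pr[X=j\mid X\ge j]=1-1/\mu$, and otherwise it is $0$.

A relevant round that does not choose $i$ resets $e_i$ or ends the game. Hence $e_i$ can exceed $m$ only if $m+1$ consecutive relevant rounds choose $i$. Summing over all levels and all starting positions of such a run, we lose with probability at most
\[
\mu^{-w/2}+kT(1-1/\mu)^{m+1}\le2^{-w/2}+kn^{w/4}\exp(-w^3)<1. \qedhere
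\]
\end{proof}

\section{Comparing Branching and Cutting}
\label{sec:comparing}

We now carry out the walk, and then translate the resulting bound to the proof systems of Section~\ref{sec:systems}.

\subsection{The Lower Bound}

\begin{theorem}
\label{thm:lower}
For fixed $\varphi$ and all sufficiently large powers of two $w$, every real refutation of $F(w,\mu)$ has more than $T=\mu^{w/2}$ lines.
\end{theorem}
\begin{proof}
Suppose that there is one of length $L\le T$. Take $\tau$ and $p$ from Lemmas~\ref{lem:flip} and~\ref{lem:table}, and set $\pi_{u,j}=1$ if and only if $j=p(u)$. This fixes $a=(\tau,\pi)$ and satisfies all pointer clauses. A \emph{position at time $t$} consists of
\begin{enumerate}[(i)]
\item a line $v$ with $1\le v\le L-t$,
\item a counter vector $e$ reached after $t$ rounds of the strategy of Lemma~\ref{lem:game},
\item a record $R=(C,\rho,\alpha)$ with $C=C(t,v,e)$, and
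\item a point $\omega\in S_{2t}\cap\Omega_\tau(e,R)$ such that $(a,\omega)$ violates $v$.
\end{enumerate}
There is a position at time $0$: take $v=L$, $e=0$, the empty record, and the point from Lemma~\ref{lem:flip}\,(1). We show that each position gives rise to one at the next time. This contradicts (i).

Consider a position at time $t$, so that $t<T$. Let the opponent forbid the levels of the blocks in $P(R)$. The strategy answers with a level $i$ such that $e_i<m$. Put $e'\coloneqq e^{+i}$.

The line $v$ is violated, so it is not an axiom for a pointer clause. If $v$ is an axiom for a copy of a clause of some $F_\lambda$, let $C'$ consist of the cells $(u,p(u))$ for the at most three auxiliary variables $u$ of that clause. If $v$ is derived, let $C'$ be the union of the sets $C(t+1,v',e')$ over its premises $v'$. These sets are defined, because a premise exists only if $v\ge2$, and then $t+1<T$. In both cases, $J\coloneqq C'\setminus C$ has at most $\varphi w$ cells.

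The tuple $(t,v,e,R,i)$ has $\varphi w+1$ successors with distinct addresses. Choose a successor $(y,x)$ whose address differs from the addresses of all owners of cells in $J$. None of these owners is the route of $(y,\tau)$, so each has a comparison that fails at $(y,\tau)$. Extend $\rho$ by choosing such a comparison for each owner on which $\rho$ is not yet defined. The old witnesses still fail, because $(y,x)$ obeys $R$.

Apply Lemma~\ref{lem:table}\,(2), where $\alpha'$ lists the canonical values on $J$ for these witnesses. We obtain $\omega'=(y,x')\in S_{2t+2}$ such that all cells of $C\cup J$ hold their canonical values, and
\[
g_v(\omega')\ge g_v(y,x)\ge g_v(\omega)>f_v(a).
\]
Thus $(a,\omega')$ violates $v$.

Suppose that $v$ is an axiom. If its clause uses a cell outside $\Gamma_p$, then a negated pointer variable satisfies it. Otherwise, all its cells lie in $C\cup J$, and it is satisfied by Lemma~\ref{lem:canonical}. Both cases contradict the violation of $v$.

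Hence $v$ is derived, and $(a,\omega')$ violates a premise $v'<v$. Restrict the witnesses and the values of $x'$ to $C(t+1,v',e')\subseteq C\cup J$. This gives a record $R'$ that $\omega'$ obeys. The $y$-part of $\omega'$ is that of the successor, so $\omega'\in\Omega_\tau(e',R')$. Therefore $(v',e',R',\omega')$ is a position at time $t+1$.
\end{proof}

\subsection{Consequences}

\begin{theorem}
\label{thm:main}
The formulas $F(w,\sqrt n)$ have size $n^{O(1)}$ and Stabbing Planes refutations of encoding length $n^{O(1)}$. Each of the following requires size $n^{\Omega(\log n/\log\log n)}$:
\begin{enumerate}[\normalfont(1)]
\item a refutation in Cutting Planes or in semantic Cutting Planes;
\item a refutation by split cuts, or by $\varphi$-term cuts for any fixed $\varphi$;
\item a monotone real interpolant.
\end{enumerate}
Here, size counts only lines, cuts or gates. In particular, Cutting Planes does not polynomially simulate Stabbing Planes.
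\end{theorem}
\begin{proof}
The upper bound follows from Theorem~\ref{thm:upper} and $B\le n$. For $\mu=\sqrt n$, we have $T=n^{w/4}$, and $w=\Theta(\log n/\log\log n)$ by \eqref{eq:params}. The lower bounds follow from Theorem~\ref{thm:lower} and Lemma~\ref{lem:models}.
\end{proof}

The quasi-polynomial simulation of \citet{Fleming21} concerns the subsystem $\mathsf{SP}^*$, whose coefficients have quasi-polynomial magnitude in the number of variables. A smaller choice of $\mu$ places our branching trees in this subsystem.

\begin{corollary}
\label{cor:small}
For every constant $c$, there is an infinite family of CNF formulas that have $\mathsf{SP}^*$ refutations of some encoding length $s$, but no Cutting Planes refutation of length at most $s^c$.
\end{corollary}
\begin{proof}
Take $\mu=w^{16h}$ for a fixed positive integer $h$. Then $B=w^{16h+6}$ is polylogarithmic in $n$. Theorem~\ref{thm:upper} hence provides $\mathsf{SP}^*$ refutations. Their encoding length, and that of the formulas, is at most $n^{c_0}$ for an absolute constant $c_0$ and all large $w$. Since $\log n\le8w\log w$, we have $T=w^{8hw}\ge n^h$. Now apply Theorem~\ref{thm:lower} and Lemma~\ref{lem:models} with $h$ large in terms of $c$ and $c_0$.
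\end{proof}

Finally, we return to the comparison of formulations. Following \citet{LM}, an affine map is \emph{mixed-integer-compatible} if it sends mixed-integer points to mixed-integer points. Their pull-back argument for split closures applies to one cut at a time, so the lower bound survives any reformulation that is reached by such a map.

\begin{corollary}
Let $P'$ be a polyhedron with integer and continuous variables. Suppose that a mixed-integer-compatible map $\psi$ sends $P(F(w,\sqrt n))$ into $P'$. Then every refutation of $P'$ by split cuts uses $n^{\Omega(\log n/\log\log n)}$ cuts.
\end{corollary}
\begin{proof}
The preimages under $\psi$ of the two sides of a split are polyhedra that cover all integer points. By induction, the preimages of the cuts form a sequence of $2$-term cuts, and $\psi$ maps each resulting polytope into the corresponding relaxation of $P'$. If the last relaxation is empty, then so is the last polytope. Theorem~\ref{thm:main}\,(2) applies.
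\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Branching on split disjunctions can be superpolynomially more efficient than cutting with them, already for CNF formulas. A branching tree keeps all comparisons on its current path. A cutting plane proof has to pass its knowledge through single inequalities, and a violating point can be moved to a fresh part of the formula while the current inequality remains violated. Since the argument uses only the order of the values of each line, it applies to monotone real circuits as well.

We do not claim that the exponent $\log n/\log\log n$ is optimal. The factor $\log\log n$ arises because each block needs more than $\log L$ children in Lemma~\ref{lem:flip}. Our branching trees also use coefficients of superpolynomial magnitude, and the argument does not decide whether a separation holds for CNF formulas when these coefficients are polynomially bounded.

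\end{document}
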